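\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\bU}{\overline{U}}

\begin{document}

\title{On the classification of semifield flocks of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classification of semifield flocks of the quadratic cone, or equivalently of commutative semifields of dimension two over the middle nucleus, has been open since the work of Cohen and Ganley in 1982. Ball, Blokhuis and Lavrauw settled the flocks of order $q^n$ with kernel $\F_q$ when $q\ge 4n^2-8n+2$. We complete the classification by adapting an idea used by Hanson and Petridis, and by Yip, for cliques in Paley graphs. We show that every semifield flock of odd order is linear or of Kantor--Knuth, Cohen--Ganley or Penttila--Williams type. For the orders $27$, $81$ and $243$ we quote published computer classifications; the proof is otherwise computer-free.
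\end{abstract}

\section{Introduction}

In this paper $Q$ is a power of an odd prime $p$, and $V=\F_Q^3$ carries the quadratic form $\Delta(a,b,c)=b^2+4ac$. A \emph{flock space} is an additive subgroup $W\subset V$ of order $Q$ such that $\Delta(w)$ is a non-square for every nonzero $w\in W$. Its \emph{kernel} is the largest subfield $\F_q$ over which $W$ is a vector space. We write $Q=q^n$ and $e=\frac{q-1}{2}$. Two flock spaces are \emph{equivalent} if one is mapped to the other by a semilinear map that preserves $\Delta$ up to a nonzero square factor and a field automorphism.

\begin{lem}\label{bij}
Let $W$ be a flock space. The map $(a,b,c)\mapsto c$ and the maps $(a,b,c)\mapsto a+b\xi-c\xi^2$, $\xi\in\F_Q$, are bijections from $W$ to $\F_Q$.
\end{lem}

\begin{proof}
The identity $\Delta=(b-2c\xi)^2+4c(a+b\xi-c\xi^2)$ shows that $\Delta$ is a square wherever one of these maps vanishes. So they are injective on $W$.
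\end{proof}

Thus $W=\{(t,g(t),f(t)):t\in\F_Q\}$ for additive maps $f,g$. The planes $tX_0-f(t)X_1+g(t)X_2+X_3=0$ then partition the cone $X_0X_1=X_2^2$ of $\mathrm{PG}(3,Q)$ with its vertex removed. Such a partition is called a \emph{semifield flock}. Cohen and Ganley \cite{CG} showed that, up to isotopy, the commutative semifields of odd order that are two-dimensional over the middle nucleus are given by the products $(x,y)\circ(u,v)=(xv+yu+g(xu),\,yv+f(xu))$ on $\F_Q^2$. They also showed that in even characteristic only fields occur. Flock spaces also describe the translation ovoids of the quadric $\mathcal{Q}(4,Q)$ and the good eggs of odd order; see \cite{BL} and \cite[Section 6]{LR}.

Three kinds of examples are known. Here $\eta$ denotes a non-square.
\begin{enumerate}[(i)]
\item $g=0$ and $f=\eta t^\sigma$, with $\sigma\in\operatorname{Aut}(\F_Q)$. These are the linear flocks ($\sigma=1$) and the Kantor--Knuth flocks. They correspond to fields and Dickson semifields.
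\item $p=3$, $g=t^3$ and $f=\eta^{-1}t+\eta t^9$, due to Cohen and Ganley \cite{CG}.
\item $Q=3^5$, $g=t^{27}$ and $f=t^9$, which comes from the Penttila--Williams ovoid \cite{PW,BLP}.
\end{enumerate}
It has been an open problem whether there are others. We recall what is known.

\begin{thm}[\cite{Th}]\label{thas}
A flock space that does not span $V$ over $\F_Q$ is equivalent to one of type \textup{(i)}.
\end{thm}

\begin{thm}[\cite{BBL,La}]\label{bbl}
If a flock space spans $V$, then $q<4n^2-8n+2$. If moreover $q$ is prime, then $q\le 2n^2-(4-2\sqrt3)n+(3-2\sqrt3)$.
\end{thm}

For fixed $q$, Theorem \ref{bbl} says nothing once $n$ is large. Computer searches have settled $n\le4$, and $n=5$ when $q=3$. We need only the following part of these results.

\begin{thm}[\cite{BTV,LP,LR}]\label{small}
For $Q\in\{27,81,243\}$, every flock space is equivalent to one of \textup{(i)--(iii)}.
\end{thm}

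Our starting point is the bound of Hanson and Petridis \cite{HP} for cliques in Paley graphs, and its extension to prime powers by Yip \cite{Yip}. On the differences of a clique, Euler's criterion allows an exponent to be shifted by $\frac{Q-1}{2}$. Yip chooses the exponent digit by digit, so that Lucas's theorem controls the degree of the auxiliary polynomial and keeps it nonzero. A flock space is a clique in the graph on $V$ joining $w,w'$ when $\Delta(w-w')$ is a non-square, so the same shift is available. We choose the digits so that the shift produces many carries, and we compare degrees instead of counting roots.

Let $K=\overline{\F}_q$, and let $E$ be the $n$-dimensional $K$-space of $\F_q$-linear maps $W\to K$. For $k\in\Z/n$, let $A_k,B_k,C_k\in E$ be the $q^k$-th powers of the three coordinate functions. Let $\tau$ be an indeterminate, and put
\[
\Delta_k=B_k^2+4A_kC_k,\qquad \ell_k(X)=A_k+B_kX-C_kX^2,\qquad x_k=\tau^{q^k},\qquad \ell_k=\ell_k(x_k).
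\]
The $\Delta_k$ and $\ell_k$ are quadratic and linear forms in $n$ variables. The classification rests on the following statement about them.

\begin{thm}\label{key}
Let $W$ be a flock space and $2\le m\le\frac{n+1}{2}$. Then
\[
\Delta_0^{e+1}\Delta_1^e\cdots\Delta_{m-1}^e\prod_{k=m}^{n-m}\ell_k^{q-1}
\]
lies in the ideal generated by the $q$-th powers of linear forms.
\end{thm}

We use Lucas's theorem in the following form: if $\binom Nj\not\equiv0\pmod p$, then there are no carries when $j$ and $N-j$ are added in base $p$, and hence none in base $q$. Our main result is deduced from the cases $m=2$ and $m=3$ of Theorem \ref{key}.

\begin{thm}\label{main}
Every flock space is equivalent to one of \textup{(i)--(iii)}.
\end{thm}

By the correspondences recalled above, this has the following consequences.

\begin{cor}
A finite commutative semifield of dimension two over its middle nucleus is isotopic to a Dickson, Cohen--Ganley or Penttila--Williams semifield, or to a field. A translation ovoid of $\mathcal{Q}(4,Q)$, $Q$ odd, is an elliptic quadric or a Kantor, Thas--Payne or Penttila--Williams ovoid.
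\end{cor}

Theorem \ref{key} is proved in Section \ref{sec2}. Section \ref{sec3} studies how the forms $\Delta_k$ are placed relative to each other. In Section \ref{sec4} we reduce to $q=3$. This case contains the examples (ii) and (iii) and is much the hardest; it occupies Section \ref{sec5}. Our arguments with minimal sets are modelled on Hamidoune's isoperimetric method \cite{Ha}.

\section{Degrees of functions}\label{sec2}

Let $\Omega$ be an algebraic closure of $K(\tau)$. We extend scalars to $\Omega$ without comment. A function $W\to\Omega$ is represented by a unique polynomial in $\F_q$-coordinates with all exponents less than $q$. The degree of this polynomial is the \emph{degree} of the function. The degree is subadditive under products and is unchanged by taking $q$-th powers. So if $u$ is $\F_q$-linear, then $\deg u^N\le s(N)$, where $s(N)$ is the sum of the base-$q$ digits of $N$.

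\begin{lem}\label{drop}
If $t,g,f:W\to\Omega$ are $\F_q$-linear and $r\ge0$, then
\[
\deg\big(t^{q^r-1}(g^2+4tf)^{(q^r+1)/2}\big)\le r(q-1)+2.
\]
\end{lem}

\begin{proof}
We may assume $r\ge1$. The number $N=\frac{q^r+1}{2}=(e,\dots,e,e+1)_q$ satisfies $2s(N)=r(q-1)+2$. By Lucas's theorem it suffices to treat the terms $t^{q^r-1+j}f^jg^{2(N-j)}$ for which $j$ and $N-j$ add without carries. The term with $j=0$ is $t^{q^r-1}g^{q^r+1}$, which satisfies the bound.

Let $j>0$, and let $q^v$ be the largest power of $q$ dividing $j$. Then $v<r$ and $s(q^r-1+j)=s(j)+v(q-1)$. We claim that $\deg g^{2(N-j)}\le2s(N-j)-v(q-1)$. This is clear if $v=0$. Otherwise $N-j=\frac{q^v+1}{2}+q^vM$ with $s(N-j)=ve+1+s(M)$, and $g^{2(N-j)}=g\cdot(g^{1+2M})^{q^v}$ has degree at most $2+2s(M)$, as claimed. So the term has degree at most $2s(j)+2s(N-j)=2s(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
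Let $t=\ell_0(\tau)$ and $r=n-2m+1$. On $W$ we have $\ell_k=t^{q^k}$ and $\Delta=(B_0-2\tau C_0)^2+4tC_0$. The form in the theorem has degree $(r+m)(q-1)+2$ and represents the function $\Delta^{(q^m+1)/2}t^{q^m(q^r-1)}$. Since $\Delta^{(Q-1)/2}=-1$ on $W\setminus\{0\}$, this function equals
\[
-\big(t^{q^r-1}\Delta^{(q^r+1)/2}\big)^{q^m}\prod_{k=n-m+1}^{n-1}\Delta^{eq^k}.
\]
By Lemma \ref{drop} its degree is at most $(r+m-1)(q-1)+2$. Hence every monomial of the form has an exponent at least $q$.
\end{proof}

The ideal in Theorem \ref{key} is generated by the $q$-th powers of any basis of linear forms. The $\ell_k$ are independent (Lemma \ref{rado} below), so we may include them in such a basis. It follows that
\begin{equation}\label{rel}
\Delta_0^{e+1}\Delta_1^e\cdots\Delta_{m-1}^e\equiv0\quad\text{modulo $\ell_m,\dots,\ell_{n-m}$ and $q$-th powers of linear forms.}
\end{equation}
This is a relation in only $2m-1$ variables.

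\section{The conjugates of a flock space}\label{sec3}

From now on $W$ is a flock space that spans $V$. Then $n\ge3$, and $U_k=\spn{A_k,B_k,C_k}$ has dimension $3$. The semilinear bijection $\varphi:u\mapsto u^q$ of $E$ maps $U_k$ to $U_{k+1}$. A subspace of $E$ is \emph{rational} if it is stable under $\varphi^n$. Lines and planes are vector subspaces of dimensions $1$ and $2$.

The form $\Delta_k$ induces a dual bilinear form $(\cdot,\cdot)$ on $U_k$, whose isotropic lines are spanned by $C_k$ and the $\ell_k(\xi)$. A \emph{tangent plane} of $U_k$ is the orthogonal complement of an isotropic line, and contains no other isotropic line. If $\Delta_k=\mu\nu+\lambda^2$, then $\spn{\mu,\lambda}$ is a tangent plane with isotropic line $\spn\mu$, and $(\lambda,\lambda)=1$, $(\mu,\nu)=2$. The form $\Delta_k$ vanishes modulo a plane of $U_k$ exactly when the plane is tangent. Modulo a non-isotropic line it has rank $2$.

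By Lemma \ref{bij}, a rational isotropic line of $U_z$ is spanned by $y_z$, where $y_k=t^{q^k}$ for an $\F_q$-linear bijection $t:W\to\F_Q$. Then $y_0,\dots,y_{n-1}$ is a basis of $E$. In particular, no isotropic line is stable under $\varphi$.

For $I\subset\Z/n$ put $U_I=\sum_{k\in I}U_k$, and define the \emph{excess} $\ex(I)=\dim U_I-|I|$. It is invariant under translation, and it is nonnegative because the $A_k$ are independent. We also have
\begin{equation}\label{sub}
\ex(I\cap J)+\ex(I\cup J)\le\ex(I)+\ex(J),
\end{equation}
with equality if and only if $U_{I\cap J}=U_I\cap U_J$.

\begin{lem}\label{basic}
\begin{enumerate}[\upshape(a)]
\item Every nonempty proper subset of $\Z/n$ has excess at least $1$.
\item If $\ex(I)=1$, $|I|\le n-2$ and $z\notin I$, then $U_I$ contains no rational isotropic line of $U_z$.
\item The forms $\Delta_k$ are pairwise non-proportional.
\end{enumerate}
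\end{lem}

\begin{proof}
(a) Let $H\ni0$ be a smallest nonempty set of excess $0$. By \eqref{sub}, $H+h=H$ for all $h\in H$, so $H$ is a subgroup, say of index $d$. Since $U_H=\spn{A_k:k\in H}$, the functions $B_0,C_0$ are $\F_{q^d}$-linear in $A_0$. So $W$ is an $\F_{q^d}$-space, and $d=1$.

(b) Otherwise $U_I=\spn{y_k:k\in I\cup\{z\}}$. Let $T\ni0$ be the smallest set with $U_0\subset\spn{y_k:k\in T}$. Then $|T|\ge3$ and $|I+T|\le|I|+1<n$. By (a), $T$ lies in no proper subgroup. Let $H$ be the stabilizer of $I+T$. Kneser's theorem \cite[Theorem 5.5]{TV} gives $|I+T|\ge|I|+|T+H|-|H|\ge|I|+2$, a contradiction.

(c) Otherwise $\Delta(W)\subset\theta\F_{q^d}$ for a non-square $\theta$ and a proper divisor $d$ of $n$. Then $\Delta/\theta$ gives $d$ quadratic forms over $\F_q$ with no common nontrivial zero on $W$, so $n=2d$ by the Chevalley--Warning theorem. Take a basis of $V$ inside $W$. The Gram determinant of $\Delta$ in this basis is $-4$ times a square, and it lies in $\theta^3\F_{q^d}^*$. All elements of $\F_{q^d}$ are squares in $\F_Q$, so $\theta$ is a square, a contradiction.
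\end{proof}

For $S\subset\{2,\dots,n-2\}$ let $L_S=\spn{\ell_k:k\in S}$. A vector or subspace is \emph{constant} if it is defined over $K$.

\begin{lem}\label{rado}
Let $D\subset E$ be constant and $I=\{k\in S:U_k\subset D+L_S\}$. Then the constant vectors of $D+L_S$ are those of $D+U_I$, and
\[
\dim(D+L_S)=\dim(D+U_I)+|S\setminus I|.
\]
Moreover $\dim L_S=|S|$, and $L_S$ contains no nonzero constant vector.
\end{lem}

\begin{proof}
Work modulo a constant subspace $D_0$, and let $J\subset S$. The product $\bigwedge_{k\in J}\ell_k(X_k)$ has degree at most $2<q$ in each $X_k$, so it vanishes at $X_k=x_k$ only if it vanishes identically. By multilinearity and Rado's theorem \cite{Ra}, the $\ell_k$, $k\in J$, are therefore independent if and only if $\dim U_{J'}\ge|J'|$ for all $J'\subset J$. Taking $D_0=0$ gives $\dim L_S=|S|$.

Now let $D_0$ be the largest constant subspace of $D+L_S$. If $J\subset S\setminus I$ were a minimal dependent set modulo $D_0$, then $L_J\equiv U_J$ by dimension, so $J\subset I$, which is absurd. So the $\ell_k$, $k\in S\setminus I$, are independent modulo $D_0$. This gives $D_0=D+U_I$ and the formula. If $D=0$, then $\ex(I)=0$, so $I$ is empty.
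\end{proof}

For $k\in S$, put $K_k=K(x_{k'})$, where $k'$ is the next element of $S$, or $k+2$ if there is none. The element $x_k$ is purely inseparable of degree at least $q$ over $K_k$. So it has the same degree over the separable closure $K_k^s$, and
\begin{equation}\label{insep}
\text{a subspace defined over $K_k^s$ that contains $\ell_k$ contains $U_k$.}
\end{equation}

\begin{lem}\label{descent}
Let $\iota:M\to E$ be a linear map of finite-dimensional $K$-spaces, and suppose that $R=\iota^{-1}(D+L_S)$ is not constant. Then there are $k\in S$ and a constant subspace $D'$, with $D'=0$ if $D=0$, such that $L'=D'+L_{\{l\in S:\,l>k\}}$ has the following properties. We have $R=\iota^{-1}(L'+\spn{\ell_k})$, the space $\iota^{-1}(L')$ is a hyperplane of $R$ defined over $K_k$, and $R$ is not defined over $K_k^s$.
\end{lem}

\begin{proof}
Try $k=\min S$ and $D'=D$. As $R$ is defined over $K(x_k)$, this works unless $R$ is defined over $K_k$. In that case we shorten $S$ and use induction. If $R=\iota^{-1}(L')$, delete $k$. Otherwise take $r\in R$ defined over $K_k$ with $\iota(r)\notin L'$. By \eqref{insep}, $U_k\subset L'+\spn{\iota(r)}=D+L_S$, which is impossible if $D=0$. Choose a constant $u\in U_k\setminus L'$, delete $k$, and replace $D$ by $D+\spn u$.
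\end{proof}

\begin{cor}\label{rigid}
Let $i,j\notin S$ be distinct.
\begin{enumerate}[\upshape(a)]
\item If $U_j\cap(D+L_S)$ is a tangent plane of $U_j$, then it is constant.
\item The space $\{(u,u')\in U_i\oplus U_j:u-u'\in L_S\}$ is not the graph of a similitude.
\item If $q\ge5$, or if $S$ has no two consecutive elements, then $U_j\cap L_S$ is zero or a non-isotropic line.
\end{enumerate}
\end{cor}

\begin{proof}
(a) A line of $U_j$ defined over $K_k$ lies in at most two tangent planes, and these are defined over $K_k^s$. Apply Lemma \ref{descent}.

(b) Suppose the restriction of a similitude to a plane is defined over $K_k$. By Witt's theorem this restriction extends to a similitude over $K_k^s$, and two extensions differ at most by the reflection in the plane. So the similitude is defined over $K_k^s$. By Lemma \ref{descent} the graph would be constant. Then $u=u'$ for all its elements by Lemma \ref{rado}, so $\Delta_i$ and $\Delta_j$ would be proportional.

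(c) Lemmas \ref{basic}(a) and \ref{rado} give $\dim(U_j+L_S)\ge|S|+2$, so $R=U_j\cap L_S$ has dimension at most $1$. Suppose it is an isotropic line. It is not constant, so Lemma \ref{descent} gives $k$ and $L'$ with $U_j\cap L'=0$. By \eqref{insep}, congruence modulo $L'$ defines a linear map $\theta:U_k\to U_j$ over $K_k$ with $R=\spn{\theta\ell_k}$. The quartic $(\theta\ell_k(X),\theta\ell_k(X))$ vanishes at $x_k$, which has degree at least $5$, so it is zero. Hence $\theta$ is a similitude or has rank $1$. The first contradicts (b), and the second makes $R$ defined over $K_k$.
\end{proof}

\section{Reduction to the kernel $\F_3$}\label{sec4}

\begin{lem}\label{conics}
Let $F,G$ be ternary quadratic forms over $\Omega$. Then $F^{e+1}G^e\notin(x^q,y^q,z^q)$ in each of the following cases.
\begin{enumerate}[\upshape(a)]
\item $F$ has rank $2$, and $G$ does not vanish at its singular point.
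\item $q\ge5$, $F$ has rank $3$, and $G$ has rank at least $2$ and is not proportional to $F$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), take $F=xy$. Then the monomial $(xy)^{e+1}z^{2e}$ occurs.

In case (b), suppose first that the conics meet with multiplicity $1$ or $2$ at a smooth point of $G$. Put this point at $(0:0:1)$, and write $F=zx+F_2$ and $G=zG_1+G_2$ with $F_2,G_1,G_2$ forms in $x,y$. The coefficient of $z^{q-1}$ in $F^{e+1}G^e$ is $\frac12x^eG_1^{e-1}(G_1F_2-xG_2)$. For multiplicity $1$ take $G_1=y$. As $F$ is irreducible, $F_2$ contains $y^2$, so $x^ey^{e+2}z^{q-1}$ occurs; note that $e+2\le q-1$. For multiplicity $2$ take $G_1=x$. Then $F_2-G_2$ contains $y^2$, so $x^{q-1}y^2z^{q-1}$ occurs.

Such a point always exists if $G$ is a pair of lines. If there is none, the conics are smooth and meet in a single point, and we may take $F=xz+y^2$ and $G=F+cx^2$ with $c\ne0$. Then $x^{e+2}y^{q-1}z^e$ has coefficient $ec\binom{q-1}{e}\ne0$.
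\end{proof}

\begin{prop}\label{three}
We have $q=3$. Moreover,
\begin{equation}\label{star}
\ex(I)\ge2\quad\text{if $I$ is a nonempty set omitting two consecutive residues, or a proper subgroup.}
\end{equation}
\end{prop}

\begin{proof}
Let $L=L_{\{2,\dots,n-2\}}$, and let $F,G$ be the images of $\Delta_0,\Delta_1$ modulo $L$. By \eqref{rel}, neither case of Lemma \ref{conics} holds.

We first show that $F$ does not have rank $2$. Suppose it does. By Lemma \ref{rado}, the constant part of $U_0+L$ is $U_I$ for a set $I$ of excess $1$ omitting $\pm1$. By Lemmas \ref{rado} and \ref{basic}(a), $U_0+U_1+L$ is the whole space. As $G$ vanishes at the singular point of $F$, the intersection $U_1\cap(U_0+L)$ is a tangent plane. By Corollary \ref{rigid}(a) it equals $U_1\cap U_I$, so it is rational. This contradicts Lemma \ref{basic}(b).

If $q\ge5$, then $F$ and $G$ have rank at least $2$ by Corollary \ref{rigid}(c). So $F$ has rank $3$ and $G$ is proportional to $F$, contrary to Corollary \ref{rigid}(b). Hence $q=3$.

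Suppose that a proper subgroup $H$ has excess $1$. Then $U_0\cap L_{H\setminus\{0\}}\ne0$ by dimension. This is a non-isotropic line by Corollary \ref{rigid}(c). It equals $U_0\cap L$, which has dimension at most $1$. So $F$ has rank $2$, a contradiction.

Finally, let $I\ni0$ be a smallest set of excess $1$ omitting two consecutive residues, if one exists. Since $I\cup(I+1)$ is proper, \eqref{sub} and minimality give $I\cap(I+1)=\emptyset$, so $|I|\le n/2$. For $h\in I$ the set $I\cup(I+h)$ is then proper, and the same argument gives $I+h=I$. So $I$ is a proper subgroup, which we have excluded.
\end{proof}

\section{The kernel $\F_3$ and the proof of the main result}\label{sec5}

In this section $q=3$ and $n\ge6$. A set of excess $2$ is called \emph{tight}. By \eqref{sub} and \eqref{star}:
\begin{equation}\label{uncross}
\begin{gathered}
\text{if $I,J$ are tight and meet, $I$ omits two consecutive residues, and $\ex(I\cup J)\ge2$,}\\
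\text{then $I\cap J$ is tight and $U_{I\cap J}=U_I\cap U_J$.}
\end{gathered}
\end{equation}
Given a rational tangent plane $P_z\subset U_z$, we write $P_k=\varphi^{k-z}P_z$, and $y_k=t^{3^k}$ spans the isotropic line of $P_k$. After an equivalence, $W=\{(t,g(t),f(t))\}$ with $P_0=\spn{t,g}$ and $\Delta=g^2+tf$, and we are free to add multiples of $t$ to $g$.

We shall use Weil's bound \cite[Theorem 5.41]{LN}: if a polynomial of degree $N$ over $\F_Q$ is not a constant times a square, then its quadratic character sum is at most $(N-1)\sqrt Q$ in absolute value.

\subsection{Tangent planes and tight sets}

\begin{lem}\label{distinct}
The planes $P_k$ are distinct.
\end{lem}

\begin{proof}
If $P_0=P_h$ with $0<h<n$, then $P_0$ contains every $y_{kh}$. So $n=2h$, and we may take $g=\gamma\bar t$ with $\gamma\neq0$, where the bar denotes the $3^h$-th power. Write $f=\sum_{j=0}^{h-1}f_j$ with $f_j\in\spn{y_j,y_{j+h}}$. Put $c_0=\gamma^2\bar t^2+tf_0$, and $c_j=tf_j$ for $j>0$. For $\lambda\in\F_{3^h}$ we have $\Delta(\lambda t)=\lambda\sum_j\lambda^{3^j}c_j(t)$.

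For fixed $t\ne0$, the sums $\sum_j\lambda^{3^j}c_j(t)$ thus form an additive group of order $3^h$ whose nonzero elements are non-squares. Blokhuis \cite{Bl} proved that a set of $3^h$ elements of $\F_{3^{2h}}$ that contains $0,1$ and has only square differences is $\F_{3^h}$. So this group is a one-dimensional $\F_{3^h}$-space. By independence of the characters $\lambda^{3^j}$, it contains every $c_j(t)$. Hence $c_0\bar c_j=\bar c_0c_j$ on $W$.

Some $f_j$ with $j>0$ is nonzero, since $\dim U_0=3$. For each such $j$, write $f_0=\alpha y_0+\beta y_h$ and use $y_h^3=y_{h+1}$ to get
\[
(\gamma^2y_{h+1}+\alpha y_0^2y_h+\beta y_0y_h^2)\bar f_j=(\bar\gamma^2y_1+\bar\alpha y_h^2y_0+\bar\beta y_hy_0^2)f_j.
\]
All exponents are at most $2$, so this is a polynomial identity. Its quadratic part gives $j=1$ and $f_1=\kappa\gamma^2y_{h+1}$ with $\kappa\in\F_{3^h}$. Its quartic part then gives $\alpha=\beta=0$. So $\Delta=\gamma^2\bar t^2(1+\kappa t\bar t)$ takes only square values, a contradiction.
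\end{proof}

\begin{lem}\label{chain}
Let $z\in\{1,2\}$. Suppose that a tight set $I$ omits $\pm1,\pm2$, and that $U_I$ contains a rational tangent plane $P_z$. Then there are $d$ coprime to $n$ and a basis $v_k$ of $E$, with $\varphi\spn{v_k}=\spn{v_{k+1}}$, such that
\begin{equation}\label{types}
U_k=\spn{v_k,v_{k+d},v_{k+2d}}\ \text{for all $k$,}\qquad\text{or}\qquad U_k=\spn{v,v_k,v_{k+d}}\ \text{for all $k$,}
\end{equation}
where in the second case $\spn v$ is stable under $\varphi$.
\end{lem}

\begin{proof}
Take $I$ minimal under inclusion. We first prove that $|I|=1$.

\emph{Step 1. One of the following holds:}
\begin{enumerate}[(A)]
\item \emph{every nonempty set of size at most $n-2$ has excess at least $2$;}
\item \emph{$I\subset z+H$ for a proper subgroup $H$.}
\end{enumerate}
Suppose (A) fails, and let $H\ni0$ be a largest set whose complement has excess $1$. Then $2\le|H|\le n/2$ by \eqref{star}. For $h\in H$, \eqref{sub} shows that the complement of $H\cup(H+h)$ has excess $1$. So $H$ is a subgroup.

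Let $C$ be a coset of $H$, with complement $C^c$, such that $C\not\subset I$ and $I\not\subset C$. By \eqref{sub}, \eqref{star} and Lemma \ref{basic}(a),
\[
\ex(I\setminus C)=2,\qquad\ex(I\cup C^c)=1,\qquad U_{I\setminus C}=U_I\cap U_{C^c}.
\]
If $z\notin C$, then $P_z\subset U_{I\setminus C}$, so $I\cap C=\emptyset$ by minimality. Now let $C=z+H$. Lemma \ref{basic}(b) applied to $C^c$ shows that $I$ meets $C$. So $I\setminus C$ is a union of cosets. Suppose it is nonempty. Lemma \ref{basic}(b) applied to $I\cup C^c$ gives $C\setminus I=\{z\}$. The $y_k$, $k\in C$, lie in $U_I$ and span $E/U_{C^c}$, which has dimension $|H|-1$. Comparing dimensions, $U_I=U_{I\setminus C}+\spn{y_k:k\in C}$. This space is invariant under $\varphi^h$ for $h\in H$, so it contains $U_z$. Then $\ex(I\cup\{z\})=1$, contrary to \eqref{star}. This proves (B).

In case (B), every nonempty subset of $z+H$ has excess at least $2$ by \eqref{star}, and all the sets formed below lie in $z+H$.

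\emph{Step 2. For $i\in I$, the set $I^i=I+z-i$ is disjoint from $I$.}
We have $z\in I^i$, so $P_z\subset U_I\cap U_{I^i}$. By \eqref{uncross} and minimality, the claim holds whenever $\ex(I\cup I^i)\ge2$. This settles case (B).

In case (A), there is an $i$ for which $I\cup I^i$ omits two residues. If $0\notin I$, take the first element of $I$ after $z$; the union omits $-2,-1$. If $0\in I$ and $z=1$, take $i=0$; it omits $-1,2$. If $0\in I$ and $z=2$, take $i=3$ if $3\in I$, omitting $-2,1$, and otherwise $i=0$, omitting $1,3$. For this $i$ the sets are disjoint, so $2|I|\le n-2$. Then any two translates of $I$ omit two residues, and the claim holds for all $i$.

\emph{Step 3.} Fix $i\in I$, and let $X=\bigcup_{i'\in I}(I+i'-i)$. Each of these translates meets $I$, so $\ex(X)\le2$ by \eqref{sub} and \eqref{star}. By Step 2, $X$ is disjoint from $I^i$. Also $U_X$ contains $P_k$ for every $k\in I^i$. So it contains the independent vectors $y_k$, $k\in X\cup I^i$, and hence $|I|\le2$.

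Suppose $|I|=2$. By Lemma \ref{distinct}, $\dim(U_X\cap U_{I^i})\ge3$, so $\ex(X\cup I^i)\le1$. This is impossible in case (B). In case (A) it gives $n-1\le|X|+2\le5$, so $n=6$ and $|X|=3$. But for $n=6$ we have $I=\{0,3\}=X$. Hence $|I|=1$.

\emph{Step 4.} We now have $P_d\subset U_0$ for some $d\ne0$. By Lemma \ref{distinct}, $U_0=P_0+P_d$. Let $v_k$ span the line $P_{k-d}\cap P_k$. If $v_0,v_d$ are independent, then $U_k=\spn{v_k,v_{k+d},v_{k+2d}}$. Otherwise $v=v_0$ spans a line stable under $\varphi^d$, and $U_k=\spn{v,y_k,y_{k+d}}$ for all $k$ in the subgroup generated by $d$; in this case rename $y_k$ as $v_k$. In both cases that subgroup has excess at most $1$, so it is $\Z/n$ by \eqref{star}.
\end{proof}

Suppose that \eqref{types} holds. Order $\Z/n$ cyclically as $0,d,2d,\dots$, so that $k$ has \emph{position} $k\delta$, where $d\delta\equiv1\pmod n$. Replacing $d$ by $-d$ and relabelling the $v_k$, we may assume $0<\delta<n/2$. The residues $0,\pm1,\pm2$ then occur in the cyclic order
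\begin{equation}\label{orders}
(0,1,2,-2,-1),\qquad(0,1,-2,2,-1),\qquad\text{or}\qquad(0,-2,1,-1,2),
\end{equation}
according as $\delta<\frac n4$, $\frac n4<\delta<\frac n3$ or $\delta>\frac n3$.

\begin{lem}\label{arcs}
Assume \eqref{types}, and let $I$ be a tight set with $m=n-|I|\ge3$. Then $I$ is an arc of the cyclic order. Let $j_1,\dots,j_m$ be the complementary arc, and let $1<s<m$.
\begin{enumerate}[\upshape(a)]
\item If $U_I\cap U_{j_s}$ is a plane, then $m=3$.
\item If $m\ge4$ and $U_I$ contains an isotropic line of $U_{j_s}$, then the first case of \eqref{types} holds and $s\in\{2,m-1\}$.
\item If $I$ contains $0,2$ and omits $-2,-1,1$, then $U_I\cap U_1$ is not a plane.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case of \eqref{types}, $\dim U_I=|I+\{0,d,2d\}|$. In the second, all coordinates of $v$ are nonzero, so $\dim U_I=\min(n,|I+\{0,d\}|+1)$. Either way $I$ has a single gap.

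Let $m\ge4$. In the first case, $U_I\cap U_{j_s}$ is a line for $s\in\{2,m-1\}$ and zero for $2<s<m-1$. In the second case it is $\spn v$, which is not isotropic. This gives (a) and (b).

In (c), the third order in \eqref{orders} must occur. If the intersection is a plane, then by (a) the residues $-2,1,-1$ have consecutive positions. So $3\delta-n=n-2\delta=1$, and $n=5$, a contradiction.
\end{proof}

The excluded configuration with $n=5$ is the Penttila--Williams example.

\subsection{Triangular relations}

Put $\varepsilon_0=1$ and $\varepsilon_1=\varepsilon_2=-1$. Call a subspace $R\subset U_0\oplus U_1\oplus U_2$ \emph{triangular} if it has a basis
\[
(\mu_0,-\mu_1,0),\quad(\mu_0,0,-\mu_2),\quad r,\quad s,
\]
where each $\mu_j$ is isotropic, $(\mu_j,r_j)=0$, and $(\mu_j,s_j)=\varepsilon_j(r_j,r_j)\ne0$ for $j=0,1,2$. Let $R^\flat$ be the span of the first two vectors. It is also the span of the elements of $R$ with a zero component. Let $\iota:U_0\oplus U_1\oplus U_2\to E$ be the sum map.

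\begin{lem}\label{tri}
If $D$ is constant and $R=\iota^{-1}(D+L_S)$ is triangular, then $R^\flat$ is constant.
\end{lem}

\begin{proof}
We use induction on $|S|$, and may assume that $R$ is not constant. Take $k$ and $L'$ from Lemma \ref{descent}, and put $R_0=\iota^{-1}(L')$. Call an object \emph{separable} if it is defined over $K_k^s$.

Suppose that $R^\flat\not\subset R_0$. Adding elements of $R^\flat$ to $r$ and $s$, we may assume that $R_0$ has a basis $w,r,s$, where $w=(\alpha_0\mu_0,\alpha_1\mu_1,\alpha_2\mu_2)$ and $\alpha_0+\alpha_1+\alpha_2=0$. The $j$-th component of $xw+yr+zs$ is isotropic along a conic
\[
y^2+2\varepsilon_j\alpha_jxz+z\lambda_j(y,z)=0,
\]
where $\lambda_j$ is linear. These three conics of $\mathbb P(R_0)$ are defined over $K_k$. The numbers $\varepsilon_j\alpha_j$ are not all equal, since otherwise $w=0$. So two of the conics meet at $\spn w$ with multiplicity exactly $2$. The multiplicity of an isolated intersection point is divisible by its inseparable degree, a power of $3$. Hence $\spn w$ is separable, and so is the tangent $\spn{w,r}$ to a conic with $\alpha_j\ne0$.

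Choose separable $r'\in\spn{w,r}\setminus\spn w$ and $s'\in R_0\setminus\spn{w,r}$. The line $\spn{\mu_j}$ is one of the two isotropic lines orthogonal to $r_j'$, so it is separable. Therefore the multiple $\mu_j'$ of $\mu_j$ with $(\mu_j',s_j')=\varepsilon_j(r_j',r_j')$ is separable. The ratio $\mu_j'/\mu_j$ does not depend on $j$. So $R^\flat$ and $R=R_0+R^\flat$ are separable, contrary to Lemma \ref{descent}.

Hence $R^\flat\subset R_0$, and we may take the $\mu_j$ over $K_k$. After adjusting the basis, one of $r,s$ lies in $R_0$ and is defined over $K_k$. If it is $r$, let $N$ be the space of all $s'$ for which $(\mu_j,s_j')/\varepsilon_j(r_j,r_j)$ is independent of $j$. If it is $s$, let $N=\spn{r,s}+\bigoplus_j\spn{\mu_j}$; here $r_j$ is separable modulo $\mu_j$, because $(r_j,r_j)\in K_k$.

In both cases $N$ is separable and contains $R$. It has a hyperplane $N_0\supset R_0$, not containing $R$, such that $R_0+\spn{w}$ is triangular with the same $R^\flat$ for every $w\in N\setminus N_0$. By \eqref{insep}, $U_k\subset\iota(N)+L'$, whereas $\ell_k\notin\iota(N_0)+L'$. Choose a constant $u\in U_k$ outside $\iota(N_0)+L'$. Then $\iota^{-1}(L'+\spn u)$ is triangular with the same $R^\flat$, and induction applies.
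\end{proof}

\subsection{The relation in five variables}

Let $S=\{3,\dots,n-3\}$ and $L=L_S$. A bar now denotes the image in the $5$-dimensional space $E/L$. For nonempty $X\subset\{0,1,2\}$, let $\rho(X)=\dim\bU_X$. Lemma \ref{rado} gives a set $I_X$ with $X\subset I_X\subset X\cup S$ such that $U_{I_X}$ is the constant part of $U_X+L$. By \eqref{star},
\[
\rho(X)=|X|+\ex(I_X)\ge|X|+2.
\]
So $\rho(j)=3$ and $\rho(012)=5$, and we identify $\bU_j$ with $U_j$. Conversely, if $J$ is tight and $X\subset J\subset X\cup S$, then counting dimensions gives $\rho(X)=|X|+2$ and $U_J\subset U_X+L$.

\begin{lem}\label{shift}
Let $I$ be a tight set that contains $2$ and omits $-2,-1,0$. Then there is a tight $J\subset I$ with $2\in J$ and $3\notin J$, such that $U_1\cap U_J=U_1\cap U_I$, and $1\in J$ if $1\in I$. Consequently, $\rho(12)=4$ implies $\rho(01)=4$.
\end{lem}

\begin{proof}
As long as $3\in I$, replace $I$ by the smaller set $I\cap(I-1)$. The set $I-1$ contains $1,2$, and the union omits $-2,-1$, so \eqref{uncross} applies. For the last claim take $I=I_{12}$ and consider $J-1$.
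\end{proof}

\begin{prop}\label{CG}
If $q=3$ and $n\ge6$, then $W$ is equivalent to an example of type \textup{(ii)}.
\end{prop}

\begin{proof}
Let $\{i,j\}=\{1,2\}$, and write $F,G,G'$ for the images of $\Delta_0,\Delta_i,\Delta_j$ modulo $L$. We compute modulo cubes of linear forms, so $F^2GG'=0$ by \eqref{rel}. Diagonalizing $F$ shows that multiplication by $F^2$ is injective on $\bU_0$, kills cubic forms in $\bU_0$, and sends $yy'$ to $(y,y')$ times a fixed nonzero sextic. Write $\tr(yy')=(y,y')$ for $y,y'\in\bU_0$.

Choose a complement $\spn{u,v}$ of $\bU_0$, and write $G=G_0+G_1+G_2$ according to the degree in $\bU_0$, and likewise for $G'$. The relation becomes
\begin{equation}\label{five}
G_0G_0'=0,\qquad G_0G_1'+G_1G_0'=0,\qquad\tr(G_0G_2'+G_1G_1'+G_2G_0')=0.
\end{equation}
We may rescale the forms, change $u,v$, and exchange $i$ and $j$. There are three cases.

\medskip
\emph{Case 1: $G_0=0$.} As $\rho(0i)\ge4$, the intersection $\bU_i\cap\bU_0$ is a tangent plane of $U_i$, and we may write $G=\mu u+\lambda^2$ with $\mu,\lambda\in\bU_0$. By \eqref{five}, $uG_0'=0$, so $G_0'\in\spn{u^2}$. Hence $G'$ vanishes modulo $\bU_{0i}=\bU_0+\spn u$, and $\bU_j\cap\bU_{0i}$ is a tangent plane of $U_j$. Its isotropic line is spanned by the coefficient $\mu'$ of $v$ in $G'$, which lies in $\bU_0$. The coefficient of $uv$ in the last equation of \eqref{five} gives
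\begin{equation}\label{orth}
(\mu,\mu')=0\quad\text{in }U_0.
\end{equation}
By Corollary \ref{rigid}(a), the two tangent planes are $U_i\cap U_{I_0}$ and $U_j\cap U_{I_{0i}}$. In particular they are rational, and Lemma \ref{chain} gives \eqref{types}.

By Lemma \ref{arcs}(c) we have $i=1$. Also $\rho(02)=5$, since otherwise $G_0'=0$ and we could take $i=2$. The space $U_{I_0}$ contains the isotropic line of $U_2\cap U_{I_{01}}$. The arc $I_{01}$ contains $0,1$ and omits $2,-2,-1$, so one of the first two orders in \eqref{orders} occurs. By Lemma \ref{arcs}(b), the first case of \eqref{types} holds, and $2$ is the second or the penultimate element of the complement of $I_0$.

Suppose the second order occurs. Then $2,-1$ have consecutive positions, and so do $-2,2$ by Lemma \ref{arcs}(a) for $I_{01}$. Thus $n-3\delta=4\delta-n=1$, so $n=7$ and $\delta=2$. Index the basis by positions, as $w_0,\dots,w_6$. Then
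\begin{gather*}
U_0=\spn{w_0,w_1,w_2},\qquad U_1=\spn{w_2,w_3,w_4},\qquad U_2=\spn{w_4,w_5,w_6},\\
U_3=\spn{w_6,w_0,w_1},\qquad U_4=\spn{w_1,w_2,w_3}.
\end{gather*}
The two tangent planes are $\spn{w_2,w_3}$ and $\spn{w_4,w_6}$, and $\mu'$ is a multiple of $w_6$. So $w_4$ is not isotropic in $U_2$, and by conjugation $w_2$ is not isotropic in $U_1$. We may therefore take $\mu=w_3+\kappa w_2$ with $\kappa\in K$.

Modulo $L=\spn{\ell_3,\ell_4}$, the vector $\mu'$ is proportional to the projection of $\ell_3(x_3)$ onto $\spn{w_0,w_1}$ along $w_6$. Likewise $\mu$ is proportional to the projection of $\ell_4(x_4)$ onto $\spn{w_1,w_2}$ along $w_3+\kappa w_2$. So \eqref{orth} has degree at most $2$ in each of $x_3$ and $x_4=x_3^3$, and it holds identically in two variables. Then the planes $\spn{w_0,w_1}$ and $\spn{w_1,w_2}$ of $U_0$ are orthogonal, which is impossible.

Hence the first order occurs, and $1,2$ have consecutive positions. So $d=1$, $I_0=\{0\}$ and $I_{01}=\{0,1\}$, and $\spn{v_2,v_3}$ is a tangent plane of $U_2$ with isotropic line $\spn{v_2}$. Taking this plane as $P_2$, we get $U_0=\spn{t,t^3,t^9}$ and $g=\gamma t^3$. Therefore
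\[
\Delta=t^2(a+bt^2+\gamma^2t^4+ct^8),\qquad\gamma c\ne0.
\]
The second factor is a non-square for all $t\ne0$, and $Q-2>7\sqrt Q$. By Weil's bound it is $c$ times the square of a monic quartic, with $c$ a non-square. As it is even and has no term in $t^6$, the quartic has the form $t^4+\kappa$. Hence $b=0$ and $ac=\gamma^4$. Dividing $g$ by $\gamma$ and $f$ by $\gamma^2$ gives example (ii) with $\eta=c/\gamma^2$.

\medskip
\emph{Case 2: $G_0$ has rank $2$ and $G_0'\ne0$.} Completing the square, we have $G=uv+\mu^2$ with $0\ne\mu\in\bU_0$. Then \eqref{five} gives
\[
G_0'=\alpha u^2+\beta v^2,\qquad G_1'=0,\qquad\tr G_2'=0,\qquad(\mu,\mu)=0\ \text{in }U_0.
\]
If $\alpha\beta\ne0$, then $\rho(12)=4$ and $\rho(01)=5$, contrary to Lemma \ref{shift}. So we may assume $G'=u^2+G_2'$. Now $\bU_i\cap\bU_{0j}=\spn{u,\mu}$ is a tangent plane of $U_i$ with isotropic line $\spn u$. By Corollary \ref{rigid}(a), it is the rational plane $P_i=U_i\cap U_{I_{0j}}$, and $u$ is a multiple of $\bar y_i$.

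\emph{Case 2a: $i=2$.} Here $F^2\bar\Delta_1$ is a nonzero multiple of $F^2u^2$. So \eqref{rel} with $m=2$ gives $F^2\bar y_2^{\,2}\,\bar\ell_2(x_2)^2\,\bar\ell_{n-2}^{\,2}=0$. Modulo $y_2$ we have $\ell_2(X)\equiv(X-\xi)(w+Xw')$, where $\xi\in K$ and $w,w'$ is a basis of $U_2/\spn{y_2}$; the factor $X-\xi$ is absent if $y_2\in\spn{C_2}$. Since $x_2$ has degree $3$ over $K(x_3)$, we deduce that
\[
F^2u^2v^2\bar\ell_{n-2}^{\,2}=F^2u^2\mu v\,\bar\ell_{n-2}^{\,2}=0.
\]
Write $\bar\ell_{n-2}\equiv\nu+\kappa v$ modulo $u$, with $\nu\in\bU_0$. These equations say that $(\nu,\nu)=\kappa(\mu,\nu)=0$. So $\nu\in\spn\mu$ or $\kappa=0$; that is, $\bar\ell_{n-2}$ lies in $\bU_2$ or in $\bU_{01}$.

Apply Lemma \ref{rado} to $S\cup\{n-2\}$. In the first case we get a set of excess $1$ omitting $-1,0,1$, contrary to \eqref{star}. In the second we get a set $I$ of excess $1$ omitting $-1,2$ with $P_2\subset U_I$, contrary to Lemma \ref{basic}(b).

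\emph{Case 2b: $i=1$.} Since $I_{02}$ is tight and $U_1\cap U_{I_{02}}$ is a plane, Lemma \ref{arcs}(c) shows that \eqref{types} fails. As $u\in\bU_2$, we have $y_1\in U_{I_2}$. Take $J\subset I_2$ from Lemma \ref{shift}. Then $y_0\in U_{J-1}\subset U_1+L$. So $\bar y_0\in\bU_0\cap\bU_1=\spn\mu$, and $y_0\in P_1+L$.

By Lemma \ref{rado}, $y_0\in P_1+U_I$ for some $I\subset S$ with $\dim(P_1+U_I)=|I|+2$. If $I$ were nonempty, then by \eqref{star} it would be tight with $P_1\subset U_I$, and Lemma \ref{chain} would give \eqref{types}. Hence $y_0\in P_1$, and we may take $g=\gamma y_{-1}$. Put $f_k=\varphi^kf$.

The plane $\bU_2\cap\bU_0$ is the orthogonal complement of $u$ in $U_2$, which is $\spn{y_2,f_2}$. So $y_2,f_2\in U_{I_0}$. The space $U_{I_0}$ also contains $y_k$ and $y_{k-1}$ for $k\in I_0$. As $I_0$ is tight, it follows that $U_{I_0}=\spn{y_k:k\in\Sigma}$, where $\Sigma=I_0\cup\{-1,2\}$, and that $I_0-1\subset\Sigma$. Thus the complement of $\Sigma$ is
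\[
\Gamma=\{1\}\cup\{l,\dots,n-2\}\qquad\text{for some }3\le l\le n-2.
\]
Let $y_s$ occur in $f$, with $s\ne0$; such an $s$ exists. Since $f_k\in U_{I_0}$ for all $k\in\Sigma\setminus\{-1\}$, we have $\Gamma-s\subset\Gamma\cup\{-1\}$. This excludes $s=-1$. If $l<n-2$, the interval $\{l,\dots,n-2\}$ must be moved into $\{l,\dots,n-1\}$, which forces $s=-1$. So $\{1,-2\}-s\subset\{1,-2,-1\}$, which gives $n=6$ and $s=3$.

Now $\Delta=\gamma^2t^{486}+at^2+bt^{28}$. For $t=\lambda^3$ with $\lambda\in\F_{27}^*$, this is $\lambda^2(\gamma^2+(a+b)\lambda^4)$. As $\lambda^4$ runs over the nonzero squares of $\F_{27}$, the norm to $\F_{27}$ of $\gamma^2+(a+b)\lambda^2$ is a non-square for all $\lambda\in\F_{27}^*$. This norm is a polynomial in $\lambda$ of degree at most $4$ whose constant term is a nonzero square. So it is not a constant times a square, and Weil's bound gives $25\le3\sqrt{27}$, a contradiction.

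\medskip
\emph{Case 3: $G_0$ and $G_0'$ have rank $1$.} By \eqref{five} we may assume $G_0=G_0'=u^2$, and the coefficients of $v$ in $G$ and $G'$ are $\mu$ and $-\mu$ for some $\mu\in\bU_0$. We have $\mu\ne0$, because $\rho(012)=5$. Both forms have rank $1$ modulo $\mu$. Taking $i=1$ and changing $u,v$, we can write
\[
G=u^2+\mu v,\qquad G'=(u+\nu)^2-\mu(v+\nu'+\kappa u),\qquad\nu,\nu'\in\bU_0.
\]
The last equation of \eqref{five} now says that $(\mu,\mu)=(\mu,\nu)=0$ and $(\nu,\nu)=(\mu,\nu')$ in $U_0$. Since $\rho(01)=5$, Lemma \ref{shift} gives $\rho(12)=5$. Hence $\nu\notin\spn\mu$, for otherwise $\bU_{12}\subset\spn{u,v,\mu,\nu'}$.

After scaling, $F=\nu^2+\mu w$, and $(\mu,\nu')=1$ gives $\nu'\equiv-w$ modulo $\spn{\mu,\nu}$. So the three forms are $u_k^2+\mu v_k$, $k=0,1,2$, where
\[
(u_0,u_1,u_2)=(\nu,u,-u-\nu),\qquad v_0-v_1-v_2\in\spn{\mu,u_0,u_1}.
\]
Thus $\iota^{-1}(L)$ is triangular. By Lemmas \ref{tri} and \ref{rado}, the intersection $U_0\cap U_1\cap U_2$ in $E$ contains an isotropic line of $U_0$. Both this line and its image under $\varphi$ lie in $U_1\cap U_2$, which is a line because $\rho(12)=5$. So an isotropic line is stable under $\varphi$, a contradiction.
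\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{thas} we may assume that $W$ spans $V$. Then $n\ge3$, and $q=3$ by Proposition \ref{three}. Theorem \ref{small} covers $n\le5$, and Proposition \ref{CG} covers $n\ge6$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLP} L. Bader, G. Lunardon and I. Pinneri, \emph{A new semifield flock}, J. Combin. Theory Ser. A 86 (1999), 49--62.

\bibitem{BBL} S. Ball, A. Blokhuis and M. Lavrauw, \emph{On the classification of semifield flocks}, Adv. Math. 180 (2003), 104--111.

\bibitem{BL} S. Ball and M. Lavrauw, \emph{Commutative semifields of rank 2 over their middle nucleus}, in: Finite Fields with Applications to Coding Theory, Cryptography and Related Areas, Springer, 2002, 1--21.

\bibitem{BTV} I. Bloemen, J. A. Thas and H. Van Maldeghem, \emph{Translation ovoids of generalized quadrangles and hexagons}, Geom. Dedicata 72 (1998), 19--62.

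\bibitem{Bl} A. Blokhuis, \emph{On subsets of $GF(q^2)$ with square differences}, Indag. Math. 46 (1984), 369--372.

\bibitem{CG} S. D. Cohen and M. J. Ganley, \emph{Commutative semifields, two dimensional over their middle nuclei}, J. Algebra 75 (1982), 373--385.

\bibitem{Ha} Y. O. Hamidoune, \emph{An isoperimetric method in additive theory}, J. Algebra 179 (1996), 622--630.

\bibitem{HP} B. Hanson and G. Petridis, \emph{Refined estimates concerning sumsets contained in the roots of unity}, Proc. Lond. Math. Soc. 122 (2021), 353--358.

\bibitem{La} M. Lavrauw, \emph{Sublines of prime order contained in the set of internal points of a conic}, Des. Codes Cryptogr. 38 (2006), 113--123.

\bibitem{LR} M. Lavrauw and M. Rodgers, \emph{Classification of 8-dimensional rank two commutative semifields}, Adv. Geom. 19 (2019), 57--64; arXiv:1606.06151.

\bibitem{LP} M. Law and T. Penttila, \emph{Classification of flocks of the quadratic cone over fields of order at most 29}, Adv. Geom. (2003), suppl., S232--S244.

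\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{PW} T. Penttila and B. Williams, \emph{Ovoids of parabolic spaces}, Geom. Dedicata 82 (2000), 1--19.

\bibitem{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942), 83--89.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Th} J. A. Thas, \emph{Generalized quadrangles and flocks of cones}, European J. Combin. 8 (1987), 441--452.

\bibitem{Yip} C. H. Yip, \emph{On the clique number of Paley graphs of prime power order}, Finite Fields Appl. 77 (2022), 101930.

\end{thebibliography}

\end{document}
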